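\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mc}[1]{\mathcal{#1}}

\title{Superquadratic Average-Case Lower Bounds for\\ Bounded-Depth Threshold Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

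\begin{abstract}
We show that Andreev's function requires threshold formulas of size $n^{5/2-o(1)}$ at every depth up to $o(\log n/\log\log n)$. The gates may have unbounded fan-in and arbitrary real weights, and the formula need only be correct on $51\%$ of the inputs. To our knowledge, superquadratic lower bounds for explicit functions were previously known only at depth two and for a special case of depth three. In the same range of depths we show that Parity requires size $n^{3/2-o(1)}$, where earlier exponents tended to $1$ with the depth.

For both functions we determine the trade-off between size and correlation up to a factor $(\log n)^{O(d)}$ at depth $d\ge4$. We also show that depth-$d$ threshold formulas of size $L$ have average sensitivity at most $L^{2/3}(\log L)^{O(d)}$, and that the exponent $2/3$ fails at logarithmic depth. Finally, we prove the conjecture of Chen, Santhanam and Srinivasan that depth-$d$ threshold circuits with $k$ gates have noise sensitivity $O(k^{d-1}\sqrt p)$.

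Our main tool is a query version of shrinkage under random restrictions, whose exponent $3/2$ does not deteriorate from one layer to the next.
\end{abstract}

\section{Introduction}

Lower bounds for circuits built from linear threshold gates weaken quickly as the depth grows. Kane and Williams~\cite{KW} proved that an explicit function needs $n^{5/2-o(1)}$ wires at depth two, and also at depth three when the output gate is a majority gate. At a general depth $d$, the known wire lower bounds for functions in $\mathsf{P}$ have the form $n^{1+c^{-d}}$. Such bounds were proved by Impagliazzo, Paturi and Saks~\cite{IPS} in the worst case and by Chen, Santhanam and Srinivasan~\cite{CSS} on average. For Parity this decay is unavoidable, since Parity has depth-$d$ circuits with $n^{1+2^{-\Omega(d)}}$ wires~\cite{PS}.

These small circuits use the output of each gate many times. It is natural to ask whether the decay persists for threshold \emph{formulas}, in which every gate is used once. At constant depth, formulas and circuits are polynomially related, so constant-depth threshold formulas of polynomial size compute exactly the functions in $\mathsf{TC}^0$. The method of Ne\v{c}iporuk~\cite{Nec} gives average-case lower bounds of $n^{2-\varepsilon}$ for threshold formulas of any depth~\cite{CSS}, but it stops at $n^2$. For De Morgan formulas the quadratic barrier was passed by Andreev~\cite{And}, who combined counting with Subbotovskaya's observation~\cite{Sub} that formulas shrink superlinearly under random restrictions. For threshold gates, the shrinkage that one gets by eliminating one layer at a time has an exponent that tends to $1$ with the depth.

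We show that this loss can be avoided. In a suitable sense, bounded-depth threshold formulas shrink with exponent $3/2$, just as a single threshold gate does. Our main result applies this to Andreev's function $A_n$, a polynomial-time computable function on $2n$ bits. The size of a formula is its number of leaves, so our lower bounds apply to wires as well.

\begin{theorem}\label{thm:main1}
Let $n$ be a sufficiently large power of $2$ and let $d\ge1$. Every threshold formula $F$ of depth at most $d$ and size $L$ satisfies
\[
\Corr(F,A_n)\le(\log n)^{5d}\sqrt{\frac{L}{n^{5/2}}+\frac1n}\,.
\]
In particular, a formula of depth $o(\log n/\log\log n)$ that agrees with $A_n$ on $51\%$ of the inputs has size $n^{5/2-o(1)}$ or more. Conversely, for $n\le L\le n^{5/2}$, some formula of depth at most $4$ and size at most $L$ has correlation $\Omega(\sqrt{L/n^{5/2}+1/n})$ with $A_n$.
\end{theorem}

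Theorem~\ref{thm:main1} combines Theorem~\ref{thm:andreev} and Proposition~\ref{prop:ub-andreev}. We obtain an equally precise answer for Parity.

\begin{theorem}\label{thm:main2}
Let $n$ be sufficiently large and let $d\ge1$. Every threshold formula of depth at most $d$ and size $L$ has correlation at most $(\log n)^{4d}L/n^{3/2}$ with Parity on $n$ bits. Conversely, for $n\le L\le n^{3/2}$, some formula of depth at most $2$ and size at most $L$ has correlation $\Omega(L/n^{3/2})$ with Parity.
\end{theorem}

Theorem~\ref{thm:main2} combines Theorem~\ref{thm:parity} and Proposition~\ref{prop:ub-parity}. It says that a formula approximating Parity gains only polylogarithmic factors from any constant number of layers beyond the second, in contrast with a circuit.

The same argument bounds the average sensitivity of a depth-$d$ formula of size $L$ by $L^{2/3}(\log L)^{O(d)}$ (Theorem~\ref{thm:inf}). Some bound on the depth is necessary here, since there are formulas of depth $O(\log L)$ with average sensitivity at least $L^{0.669}$ (Proposition~\ref{prop:deep}).

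Our last result concerns circuits with few gates and settles a conjecture made in~\cite[Section 3]{CSS}.

\begin{theorem}\label{thm:main3}
A threshold circuit $C$ of depth $d$ with $k$ gates satisfies $\NS_p(C)\le3k^{d-1}\sqrt p$ for all $p\in(0,1/2]$.
\end{theorem}

Theorem~\ref{thm:main3} is proved in Section~\ref{sec:gates}.

We do not obtain a superquadratic lower bound for threshold formulas of unrestricted depth, and we do not improve the known wire lower bounds for circuits.

\subsection{Related work}

\paragraph{Formula size.}
H\aa stad~\cite{Has} showed that De Morgan formulas have shrinkage exponent $2$, which gives an $n^{3-o(1)}$ lower bound for Andreev's function. Chockler and Zwick~\cite{CZ} proved nontrivial shrinkage for unate gates of bounded fan-in, with an exponent that tends to $1$ as the fan-in grows.

The closest work to ours is that of Kane and Williams~\cite{KW}. A depth-two circuit is a formula, and at depth two they obtained the exponents $3/2$ for Parity and $5/2$ for Andreev's function. The Parity bound was found independently in~\cite{CSS}. Our passage from shrinkage to Andreev's function follows~\cite{And,KW}, and we count small threshold formulas as in~\cite{CSS}. The new ingredient is the shrinkage lemma. The $n^{2-\varepsilon}$ bound of~\cite{CSS} remains stronger than ours in two respects: it holds at every depth, and it gives exponentially small correlation for a generalization of Andreev's function.

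\paragraph{Wire and gate complexity of circuits.}
Zhou and Li~\cite{ZL} recently brought the constant $c$ in the worst-case bound $n^{1+\Omega(c^{-d})}$ down to $2$. Chen and Tell~\cite{CT} showed that such bounds with $c$ arbitrarily close to $1$, for certain $\mathsf{NC}^1$-complete problems, would separate $\mathsf{TC}^0$ from $\mathsf{NC}^1$. At depth two, an exponential lower bound with arbitrary weights has recently been reported; see the discussion in~\cite{Tom}. For the situation at depth three see~\cite{LRWW}.

For depth-$d$ circuits with $k$ gates, it is shown in~\cite{CSS} that $\NS_{p^{d-1}q}=O(k\sqrt p+\sqrt q)$, and noted there that the method of Gopalan and Servedio~\cite{GS} gives $\NS_p=O(k2^k\sqrt p)$. The conjecture in Theorem~\ref{thm:main3} asked for the dependence on $k$ of the first bound together with the dependence on $p$ of the second.

\paragraph{Restrictions of a single gate.}
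By Peres' theorem~\cite{Per}, a threshold gate has expected variance $O(\sqrt p)$ after a random restriction that leaves each variable free with probability $p$. The structural lemma of~\cite{CSS} shows that the gate becomes extremely biased except with probability $p^{\Omega(1)}$. The exponent was improved to $1/2$, up to logarithmic factors, by Kabanets, Kane and Lu~\cite{KKL}; see also~\cite{HHTT}. We use a statement of this kind (Lemma~\ref{lem:gate}) and include a short proof.

\subsection{Proof techniques}

The difficulty is already visible at depth two. Let $S$ be the number of input bits equal to $1$, and consider a gate that compares $S-2\sum_iT_i$ with a threshold, where each $T_i$ is itself a $0/1$-valued threshold of $S$. This gate reads every variable directly, so one might expect a random restriction to move it far from its threshold. That need not happen, because the $T_i$ can cancel the fluctuations of $S$. The usual remedy is to restrict until the lower gates have disappeared, and only then to apply anticoncentration to the upper gate. The randomness spent on the lower layer is then wasted for the upper one, and the exponent deteriorates at each layer.

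We instead ask how many of the free variables must be \emph{queried} before the formula is known, up to a tiny error, to be a constant or a single literal. Lemma~\ref{lem:main} shows that about $p^{3/2}L$ queries suffice on average.

Suppose this is known for the subformulas feeding the output gate, at every rate $q$. Given a restriction of rate $p$, our algorithm pretends that some of the fixed variables are still free, so that the rate appears to be $q>p$, and runs the algorithms for the subformulas. They ask about $q^{3/2}L$ questions, but only a $p/q$ fraction of these concern variables that are really free. Once they finish, the output gate is a linear threshold function of the variables they did not query. The random values that were hidden from the subformulas now act on this function, and nothing can cancel them. So the gate remains undecided with probability only about $\sqrt{p/q}$, and only in that case do we double $q$ and continue. The expected cost of a round is about
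\[
q^{3/2}L\cdot\frac pq\cdot\sqrt{\frac pq}=p^{3/2}L,
\]
whatever the value of $q$. Thus a layer costs a polylogarithmic factor and leaves the exponent unchanged.

Theorem~\ref{thm:main3} handles the same cancellations in a simpler way. We orient each variable according to the sign of its direct weight in a gate. The gate can move against this orientation only when one of its input gates moves, and the excess of the other moves over these is a single Fourier coefficient.

\section{Preliminaries}

We write $\log$ for the logarithm to base $2$. All constants hidden in asymptotic notation, and all thresholds implicit in ``sufficiently large,'' are independent of the depth.

\subsection{Basic Boolean function definitions}

Boolean functions map $\pmo^n$ to $\pmo$, and inputs are uniformly distributed. We write $\ip fg=\E_x[f(x)g(x)]$, $\Corr(f,g)=|\ip fg|$ and $\Par_n(x)=\prod_jx_j$. A \emph{$1$-junta} is a constant, a variable, or a negated variable.

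Let $D_jf(x)=(f(x^{j\to1})-f(x^{j\to-1}))/2\in\{-1,0,1\}$. We set $\hat f(j)=\E[D_jf]$ and $\Inf_j(f)=\Pr[D_jf\ne0]$. The \emph{average sensitivity} of $f$ is $\Inf(f)=\sum_j\Inf_j(f)$. Parseval's identity gives $\sum_j\hat f(j)^2\le1$. For each $j$ we have
\begin{equation}\label{eq:par}
\ip f{\Par_n}=\E\Bigl[D_jf(x)\prod_{i\ne j}x_i\Bigr].
\end{equation}
The \emph{noise sensitivity} $\NS_p(f)$ is the probability that $f$ changes value when each bit of a random input is flipped independently with probability $p$. It is nondecreasing in $p$ on $[0,1/2]$; see~\cite{OD}.

A \emph{$p$-random subset} of a set contains each element independently with probability $p$. A \emph{$p$-random restriction} leaves free a $p$-random subset $I$ of the variables and gives the others independent uniform values. We call $p$ \emph{dyadic} if $p=2^{-k}$ for an integer $k\ge0$.

\subsection{Threshold gates and formulas}

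A \emph{threshold gate} with label $(w,\theta)$ computes $\sgn(\sum_iw_ix_i-\theta)$, where the $w_i$ and $\theta$ are real and $\sgn(0)=-1$. A \emph{threshold formula} is a rooted tree whose internal nodes are threshold gates and whose leaves are labeled by $1$-juntas. Its \emph{size} is the number of leaves. The \emph{depth} of a formula or circuit is the largest number of gates on a directed path.

Following~\cite{CSS}, a gate is \emph{$t$-imbalanced} if $|\theta|\ge t\|w\|_2$ and \emph{$t$-balanced} otherwise. Its \emph{likely value} is $\sgn(-\theta)$. When we fix some inputs of a gate, we absorb their contribution into $\theta$.

\begin{theorem}[\cite{RSO}; see also {\cite[Section 2.2]{CSS}}]\label{thm:rso}
For fixed Boolean functions $f_1,\dots,f_s$ on $m$ variables, there are at most $2^{O(ms)}$ functions of the form $\sgn(\sum_iw_if_i-\theta)$.
\end{theorem}

Let $\mc C_{m,G}$ be the set of functions on $m$ variables computed by threshold formulas with at most $G$ gates and any number of leaves. This set is closed under negating variables.

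\begin{corollary}\label{cor:count}
$|\mc C_{m,G}|\le2^{O((G+1)m^2)}$ for all $m\ge1$ and $G\ge0$.
\end{corollary}

\begin{proof}
Formulas without gates compute $2m+2$ functions. Otherwise, the gates form one of $2^{O(G)}$ rooted trees. Choose the functions at the gates from the bottom up. A gate with $r$ gates among its children computes a threshold function of these $r$ functions and the $m$ variables, so Theorem~\ref{thm:rso} leaves $2^{O(m(m+r))}$ choices for it. The values of $r$ sum to less than $G$.
\end{proof}

\subsection{Andreev's function}

Let $n=2^m$. Split $y\in\pmo^n$ into $m$ blocks, each of size between $n/(2m)$ and $2n/m$, and let $\pi(y)\in\pmo^m$ list the parities of the blocks. View $z\in\pmo^n$ as the truth table of a function $z:\pmo^m\to\pmo$. Andreev's function~\cite{And} is
\[
A_n(z,y)=z(\pi(y)).
\]

\subsection{Concentration and anticoncentration bounds}

\begin{fact}\label{fact:sums}
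Let $S=\sum_{i=1}^Mw_ix_i$ with $x$ uniform in $\pmo^M$, and let $\sigma=\|w\|_2$.
\begin{enumerate}
\item (Hoeffding) If $\sigma,t>0$, then $\Pr[S\ge t\sigma]\le e^{-t^2/2}$.
\item (Paley--Zygmund, using $\E[S^4]\le3\sigma^4$) $\Pr[|S|\ge\sigma/2]\ge3/16$.
\item (Erd\H{o}s~\cite{Erd}) If $|w_i|\ge s>0$ for all $i$, then $S$ lies in any given half-open interval of length $2s$ with probability at most $\binom M{\lfloor M/2\rfloor}2^{-M}\le1/\sqrt{M+1}$.
\end{enumerate}
\end{fact}

By the first item, a $t$-imbalanced gate differs from its likely value with probability at most $e^{-t^2/2}$.

\section{Noise sensitivity of threshold circuits with small gate complexity}\label{sec:gates}

We begin with Theorem~\ref{thm:main3}, whose proof is independent of the later sections. For a gate $g$ of a circuit $C$, let $P(g)$ be the number of directed paths from $g$ to the output gate, with parallel wires merged. The output gate has one such path. Let $P(C)=\sum_gP(g)$. We identify each gate with the function it computes.

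\begin{theorem}\label{thm:paths}
For every threshold circuit $C$ on $n$ variables and every $j\in[n]$,
\[
\Inf_j(C)\le2\sum_gP(g)\,|\hat g(j)|.
\]
Consequently $\Inf(C)\le2P(C)\sqrt n$, and $\NS_p(C)\le3P(C)\sqrt p$ for $p\in(0,1/2]$.
\end{theorem}

The proof extends the standard argument for unate functions. Kane~\cite{Kane} used a related signed count of edges for intersections of halfspaces.

\begin{proof}
For every Boolean function $f$ and sign $s$,
\begin{equation}\label{eq:down}
2\Pr[sD_jf=-1]=\Inf_j(f)-s\hat f(j).
\end{equation}
Consider a gate $v$ that reads gates $u_1,\dots,u_r$ with nonzero weights $w_1,\dots,w_r$, and possibly some variables. Let $s$ be the sign of the weight with which $v$ reads $x_j$, chosen arbitrarily if that weight is zero. If changing $x_j$ from $-s$ to $s$ decreases $v$, then it decreases some $w_iu_i$. That is, $sD_jv=-1$ implies $s\,\sgn(w_i)D_ju_i=-1$ for some $i$. A union bound and~\eqref{eq:down} give
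\[
\Inf_j(v)-s\hat v(j)\le\sum_i\bigl(\Inf_j(u_i)+|\hat u_i(j)|\bigr).
\]
So the quantity $J(f)=\Inf_j(f)+|\hat f(j)|$ satisfies $J(v)\le2|\hat v(j)|+\sum_iJ(u_i)$. Unfolding this from the output gate proves the first claim. The second follows from $\sum_j|\hat g(j)|\le\sqrt n$.

For the third claim we use the standard reduction behind Peres' theorem~\cite{Per,OD}. Let $m=\lfloor1/p\rfloor\ge2$. Choose $x\in\pmo^n$ and $\beta:[n]\to[m]$ uniformly, and define $C'$ on $\pmo^m$ by $C'(u)=C((x_ju_{\beta(j)})_{j\in[n]})$. Then $C'$ is computed by a threshold circuit with $P(C')\le P(C)$. Flipping a random coordinate of a random $u$ flips each bit of a uniform input to $C$ independently with probability $1/m$. Since $m\ge1/(2p)$,
\[
\NS_p(C)\le\NS_{1/m}(C)=\frac{\E[\Inf(C')]}m\le\frac{2P(C)}{\sqrt m}\le3P(C)\sqrt p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
A path to the output gate is determined by the set of its other gates, which consists of at most $d-1$ out of $k-1$ gates. Hence $P(C)\le k^{d-1}$.
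\end{proof}

By~\eqref{eq:par} we also get $\Corr(C,\Par_n)\le\Inf(C)/n\le2k^{d-1}/\sqrt n$. This is $n^{-1/2+o(1)}$ for constant $d$ and $k=n^{o(1)}$, as anticipated in~\cite{CSS}.

\section{Correlation bounds against bounded-depth threshold formulas}\label{sec:formulas}

In this section we state our main lemma and deduce the correlation bounds from it. The lemma is proved in Section~\ref{sec:proof}.

\begin{definition}[Evaluators]
A \emph{$p$-evaluator} for $f:\pmo^n\to\pmo$ is a randomized algorithm with no bound on its running time. It is given a set $I\subseteq[n]$ and the bits of $x$ outside $I$. It adaptively queries distinct bits of $x$ inside $I$, and then outputs a $1$-junta $h$. Its \emph{cost} is the expected number of queries, and its \emph{error} is $\Pr[h(x)\ne f(x)]$. Both are taken over a uniform $x$, an independent $p$-random set $I$, and the coins of the algorithm.
\end{definition}

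The evaluator is not required to read the variable on which $h$ depends. Without this convention, even a single variable would have cost $p$.

\begin{lemma}[Main Shrinkage lemma]\label{lem:main}
Let $F$ be a threshold formula on $n$ variables, of size $L$ and depth at most $d$. Let $p=2^{-k}$ be dyadic and let $t\ge1$. Then $F$ has a $p$-evaluator with
\[
\text{cost}\le\bigl(100(k+1)t\bigr)^d\,p^{3/2}L
\qquad\text{and}\qquad
\text{error}\le\bigl(2(k+1)\bigr)^d\,nL\,e^{-t^2/2}.
\]
\end{lemma}

Taking $t=\log n$ gives the form that we use.

\begin{corollary}\label{cor:main}
Let $n$ be sufficiently large, $d\le\log n$ and $L\le n^3$, and let $p\ge1/n$ be dyadic. Every threshold formula on $n$ variables of size $L$ and depth at most $d$ has a $p$-evaluator with cost at most $(\log n)^{3d}p^{3/2}L$ and error at most $n^{-10}$.
\end{corollary}

The correlation bounds below are trivial if $d>\log n$ or $L>n^3$, so in their proofs we assume that neither holds.

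\subsection{Correlation bounds for Parity}

\begin{theorem}\label{thm:parity}
For sufficiently large $n$ and all $d\ge1$, every threshold formula $F$ of size $L$ and depth at most $d$ satisfies $\Corr(F,\Par_n)\le(\log n)^{4d}L/n^{3/2}$.
\end{theorem}

\begin{proof}
Choose a dyadic $p\in[2/n,4/n)$ and run the evaluator of Corollary~\ref{cor:main}. Let $\mc E$ be the event that $|I|\ge2$. It is independent of $x$ and has probability at least $1/2$. Let $\mc N$ be the event that the evaluator makes no query.

The set $I$, the bits outside $I$ and the coins determine whether $\mc E\cap\mc N$ occurs, and if it does they determine $h$. A $1$-junta is uncorrelated with the parity of two or more free variables. Hence $\E[h(x)\Par_n(x)\one_{\mc E\cap\mc N}]=0$, and
\begin{align*}
\tfrac12\Corr(F,\Par_n)\le\bigl|\E[F(x)\Par_n(x)\one_{\mc E}]\bigr|
&\le\Pr[\neg\mc N]+2\Pr[h(x)\ne F(x)]\\
&\le8(\log n)^{3d}L/n^{3/2}+2n^{-10}.
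\end{align*}
The last step uses that $\Pr[\neg\mc N]$ is at most the cost.
\end{proof}

\begin{theorem}\label{thm:inf}
For sufficiently large $L$ and all $d\ge1$, every threshold formula $F$ of size $L$ and depth at most $d$ satisfies $\Inf(F)\le(\log L)^{4d}L^{2/3}$.
\end{theorem}

\begin{proof}
By adding or removing unused variables, assume that $n=L$. Since $\Inf(F)\le L$, we may assume $d\le\log L$. Choose a dyadic $p\in(L^{-2/3}/2,L^{-2/3}]$ and take the evaluator of Corollary~\ref{cor:main}. Its cost is at most $(\log L)^{3d}$.

Fix $I$, the bits outside $I$ and the coins. Let $g(x)$ be the value at $x$ of the $1$-junta that the evaluator outputs on $x$. One further query determines $g(x)$. So the number of $j\in I$ to which $g$ is sensitive at $x$ is at most one more than the number of queries. If $F$ is sensitive to $j$ at $x$ and $g$ is not, then $g$ and $F$ differ at $x$ or at its $j$th neighbor. Taking expectations,
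\[
p\,\Inf(F)=\E\bigl|\{j\in I:D_jF(x)\ne0\}\bigr|\le1+(\log L)^{3d}+2n\cdot n^{-10}.\qedhere
\]
\end{proof}

The Fourier weight of $F$ above degree $\Inf(F)/\varepsilon$ is at most $\varepsilon$. So the algorithm of Linial, Mansour and Nisan~\cite{LMN} learns these formulas to constant error under the uniform distribution in time $n^{L^{2/3}(\log L)^{O(d)}}$. At any constant depth this is subexponential for $L\le n^{3/2-\Omega(1)}$.

\subsection{Correlation bounds for Andreev's function}

\begin{theorem}\label{thm:andreev}
For sufficiently large $n=2^m$ and all $d\ge1$, every threshold formula $F$ of size $L$ and depth at most $d$ satisfies $\Corr(F,A_n)\le m^{5d}\sqrt{L/n^{5/2}+1/n}$.
\end{theorem}

\paragraph{Proof idea.}
We fix a random table $z$ and leave one variable free in each block of $y$. Andreev's function then becomes the random function $z$, up to negations of its inputs. By the main lemma, only about $L/n^{3/2}$ gates of the formula still depend on two or more variables. A formula with so few gates has a short description and cannot correlate well with $z$.

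\begin{proof}
Call $z$ \emph{typical} if
\begin{equation}\label{eq:typical}
\Corr(z,g)\le c\,m\sqrt{(G+1)/n}\qquad\text{for all }G\ge0\text{ and all }g\in\mc C_{m,G},
\end{equation}
where $c$ is a large absolute constant. For fixed $G$ and $g$, a uniform $z$ violates this with probability at most $2e^{-c^2m^2(G+1)/2}$, by Fact~\ref{fact:sums}. By Corollary~\ref{cor:count} and a union bound, $z$ is typical with probability at least $1-1/n$.

Fix a typical $z$. Let $F_z$ be the formula in $y$ obtained by substituting $z$ into the leaves of $F$. Choose a dyadic $p\in[m^2/n,2m^2/n)$, a $p$-random set $I\subseteq[n]$, and a uniform $y$. Let $\mc E$ be the event that $I$ meets every block. It is independent of $y$ and has probability at least $1-me^{-m/2}\ge1/2$. When $\mc E$ occurs, let $J$ consist of the first element of $I$ in each block, and let $\rho$ fix the variables outside $J$ according to $y$.

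For a gate $v$ of $F_z$, let $F_v$ be the subformula rooted at $v$ and let $L_v$ be its size. Call $v$ \emph{live} if $F_v|_\rho$ is not a $1$-junta. We claim that
\begin{equation}\label{eq:live}
\Pr[\mc E\text{ occurs and }v\text{ is live}]\le m^{3d}p^{3/2}L_v+n^{-9}.
\end{equation}
Run the evaluator of Corollary~\ref{cor:main} for $F_v$. It makes a query with probability at most $m^{3d}p^{3/2}L_v$. Let $\mc B$ be the event that $\mc E$ occurs, $v$ is live, and no query is made. The set $I$, the coins and the bits outside $J$ determine whether $\mc B$ occurs, and if it does they determine the output $h$. In that case $h|_\rho$ is a $1$-junta and $F_v|_\rho$ is not, so they differ on at least one of the $2^m=n$ assignments to $J$. The error of the evaluator is therefore at least $\Pr[\mc B]/n$. Hence $\Pr[\mc B]\le n^{-9}$, which proves~\eqref{eq:live}.

Each leaf lies below at most $d$ gates. So $\sum_vL_v\le dL$, and there are at most $dL$ gates. Let $G$ be the number of live gates. Summing~\eqref{eq:live} gives
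\[
\E[G\mid\mc E]\le2dL\bigl(m^{3d}p^{3/2}+n^{-9}\bigr)\le6d\,m^{3d+3}L/n^{3/2}+1.
\]

Replace each maximal subformula whose root is not live by a leaf. This shows that $F_z|_\rho\in\mc C_{m,G}$. The function $A_n(z,\cdot)|_\rho$ is $z$ with some of its inputs negated, so~\eqref{eq:typical} bounds the correlation of these two functions. Conditioned on $\mc E$ and on $I$, the string $y$ is still uniform. Averaging over $\rho$ and applying Jensen's inequality, we get
\[
\Corr\bigl(F_z,A_n(z,\cdot)\bigr)\le c\,m\sqrt{\frac{\E[G\mid\mc E]+1}n}
\le c\,m\sqrt{\frac{6d\,m^{3d+3}L}{n^{5/2}}+\frac2n}\,.
\]
Averaging over $z$ adds at most $1/n$ for the tables that are not typical. As $1\le d\le m$ and $m$ is large, the stated bound follows.
\end{proof}

\section{Proof of the Main Shrinkage Lemma (Lemma~\ref{lem:main})}\label{sec:proof}

\subsection{A single gate}

The following lemma is a version of the restriction lemmas in~\cite{CSS,KKL}. Our proof combines the random partition from Peres' theorem with the Littlewood--Offord bound of Erd\H{o}s.

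\begin{lemma}\label{lem:gate}
Let $\phi$ be a threshold gate, let $t\ge1$, and let $\delta=1/r$ for a positive integer $r$. After a $\delta$-random restriction, $\phi$ is $t$-balanced with probability at most $14t\sqrt\delta$.
\end{lemma}

\begin{proof}
Let $(w,\theta)$ be the label of $\phi$. Put each variable into one of $r$ blocks independently and uniformly. A uniformly chosen block is then a $\delta$-random set. So it suffices to prove the bound for a fixed partition, when a uniformly chosen block is left free.

Let $S_b=\sum_{j\text{ in block }b}w_jx_j$, and let $\sigma_b$ be the Euclidean norm of the weights in block $b$. Number the blocks so that $\sigma_1\ge\dots\ge\sigma_r$. If block $a$ is left free, the gate is $t$-balanced exactly when
\begin{equation}\label{eq:balanced}
\Bigl|\theta-\sum_{b\ne a}S_b\Bigr|<t\sigma_a.
\end{equation}
This is impossible if $\sigma_a=0$, so assume $\sigma_a>0$.

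Call a block $b<a$ \emph{large} if $|S_b|\ge\sigma_a/2$, and let $M$ be the number of large blocks. By item 2 of Fact~\ref{fact:sums}, $M$ stochastically dominates $\Bin(a-1,3/16)$. It follows that $\E[1/(M+1)]\le16/(3a)$.

Condition on all the values $|S_b|$ and on the signs of the $S_b$ for the blocks that are not large. The remaining $M$ signs are independent and uniform. The interval in~\eqref{eq:balanced} is covered by $\lceil2t\rceil\le3t$ half-open intervals of length $\sigma_a$. By item 3 of Fact~\ref{fact:sums} and Jensen's inequality, the probability of~\eqref{eq:balanced} is at most
\[
\E\Bigl[\frac{3t}{\sqrt{M+1}}\Bigr]\le3t\sqrt{\frac{16}{3a}}\le\frac{7t}{\sqrt a}\,.
\]
The average of $7t/\sqrt a$ over $a\in[r]$ is at most $14t/\sqrt r$.
\end{proof}

\subsection{The induction}

\paragraph{Proof overview.}
We run the evaluators of the subformulas at the rates $p,2p,4p,\dots$, as described in the introduction. One point needs care. The number of queries made at rate $2q$ may be correlated with the event that the output gate is still undecided after rate $q$, so we cannot simply multiply the two estimates. We therefore test whether to halt before each individual query, and we bound the probability of each query separately.

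\begin{proof}[Proof of Lemma~\ref{lem:main}]
Fix $n$ and $t$. We use induction on $d$, for all dyadic $p$ at once. A leaf is a $1$-junta, so it has an evaluator with cost $0$ and error $0$.

Now let $d\ge1$ and $F=\phi(F_1,\dots,F_r)$, where $\phi$ is a threshold gate. The $F_i$ have depth at most $d-1$ and their sizes sum to $L$. Put
\[
K=\bigl(100(k+1)t\bigr)^{d-1},\qquad
\eta=\bigl(2(k+1)\bigr)^{d-1}nL\,e^{-t^2/2},\qquad
Q=\{p,2p,4p,\dots,1\}.
\]
The set $Q$ has $k+1$ elements.

\paragraph{The subroutines.}
We are given $I_p=I$. Using our own coins, we choose sets $I_p\subseteq I_{2p}\subseteq\dots\subseteq I_1=[n]$, where $I_{2q}$ is obtained from $I_q$ by adding each missing element independently with probability $q/(1-q)$. The sets have the same joint distribution as $I_q=\{j:\tau_j\le q\}$ for independent uniform $\tau_j\in[0,1]$. In particular, $I_q$ is a $q$-random set. Also, conditioned on $I_q$ and the larger sets, $I_p$ is a $(p/q)$-random subset of $I_q$. For convenience put $I_2=[n]$.

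For $q\in Q$, let $B_q$ be the following procedure. It runs the $q$-evaluators of $F_1,\dots,F_r$ one after another, with fresh coins, on the set $I_q$ and the bits outside $I_q$. It never queries the same bit twice. From their outputs $h_1,\dots,h_r$ it forms
\[
\Phi_q=\phi(h_1,\dots,h_r).
\]
Each $h_i$ is a $1$-junta, so after collecting terms $\Phi_q$ is a single threshold gate on $x_1,\dots,x_n$. By the induction hypothesis,
\begin{equation}\label{eq:ih}
\E[\text{number of queries of }B_q]\le Kq^{3/2}L
\qquad\text{and}\qquad
\Pr[\Phi_q(x)\ne F(x)]\le\eta.
\end{equation}
Finally, let $B_2$ query the variables occurring in $F$, one at a time. It makes at most $L$ queries, so the first bound in~\eqref{eq:ih} holds for $q=2$ as well.

We regard the complete runs of all these procedures as random variables, whether or not the evaluator below gets as far as simulating them.

\paragraph{The evaluator.}
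First run $B_p$. Then, for each $q\in Q$ in increasing order, simulate $B_{2q}$ as follows.

Suppose that the $s$th query of $B_{2q}$ is to $x_j$. Let $U$ be the set of indices in $I_q$ that are queried neither by $B_q$ nor among the first $s-1$ queries of $B_{2q}$. At this point we know every bit outside $U\cap I_p$. Indeed, the bits outside $I_p$ were given to us, and the bits in $I_p\setminus U$ were needed for queries that we have already answered. So if $j\notin U\cap I_p$, we answer the query at no cost.

If $j\in U\cap I_p$, we first perform a \emph{test}. For $b\in\pmo$, let $\Phi^b$ be the gate on the variables in $(U\cap I_p)\setminus\{j\}$ obtained from $\Phi_q$ by setting $x_j=b$ and giving the variables outside $U\cap I_p$ their known values. The test \emph{passes} if both $\Phi^{1}$ and $\Phi^{-1}$ are $t$-imbalanced.
\begin{itemize}
\item If the test passes, we halt. We output the function of $x_j$ whose value at $x_j=b$ is the likely value of $\Phi^b$.
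\item If the test fails, we query $x_j$, unless we know it already, and continue the simulation.
\end{itemize}
If we complete the simulation of $B_2$ without halting, we know all variables occurring in $F$, and we output the constant $F(x)$.

\paragraph{Conditioning on one step.}
Fix $q\in Q$ and $s\in[n]$, and put $\delta=p/q$. Let $\mc H$ consist of the following data:
\begin{itemize}
\item the sets $I_q$ and $I_{2q}$, and the coins of $B_q$ and $B_{2q}$;
\item the bits of $x$ outside $I_q$, which include all bits given to $B_q$ and $B_{2q}$ as input;
\item the answers to the first $s-1$ queries of $B_{2q}$, or to all of them if there are fewer;
\item the answers to all queries of $B_q$.
\end{itemize}
These data determine $\Phi_q$ and whether $B_{2q}$ makes an $s$th query. If it does, they also determine $j$ and $U$.

The bits recorded in $\mc H$ can be revealed one at a time, with the position of each determined by the sets, the coins and the bits revealed earlier. They are exactly the bits outside $U$. Hence, conditioned on $\mc H$, the bits in $U$ are independent and uniform. Moreover, $B_q$ and $B_{2q}$ depend on the chain of sets only through $I_q$ and $I_{2q}$. So, conditioned on $\mc H$, the set $I_p$ is a $\delta$-random subset of $I_q$ and is independent of $x$.

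\paragraph{The cost.}
Let $T_{q,s}$ be the event that $B_{2q}$ makes an $s$th query, its index $j$ lies in $U\cap I_p$, and the test fails. Condition on a value of $\mc H$ for which this query exists and $j\in U$. Then $j\in I_p$ with probability $\delta$. Condition on this as well.

For each $b$, setting $x_j=b$ and substituting the bits outside $U$ turns $\Phi_q$ into a fixed gate on $U\setminus\{j\}$. By the previous step, $\Phi^b$ is a $\delta$-random restriction of that gate. As $1/\delta$ is an integer, Lemma~\ref{lem:gate} and a union bound over $b$ show that the test fails with probability at most $28t\sqrt\delta$. Therefore
\[
\Pr[T_{q,s}]\le28t\,(p/q)^{3/2}\,\Pr[B_{2q}\text{ makes at least }s\text{ queries}].
\]
Summing over $s$ and using~\eqref{eq:ih},
\[
\sum_s\Pr[T_{q,s}]\le28t\,(p/q)^{3/2}\cdot K(2q)^{3/2}L\le80t\,Kp^{3/2}L.
\]
Every query that the evaluator makes after running $B_p$ corresponds to a different event $T_{q,s}$. So its cost is at most
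\[
\bigl(1+80(k+1)t\bigr)Kp^{3/2}L\le\bigl(100(k+1)t\bigr)^dp^{3/2}L.
\]

\paragraph{The error.}
Let $W_{q,s}$ be the event that $B_{2q}$ makes an $s$th query, its index $j$ lies in $U\cap I_p$, the test passes, and $\Phi_q(x)$ differs from the likely value of $\Phi^{x_j}$. Condition on $\mc H$, on $I_p$, on $x_j$ and on the bits outside $U\cap I_p$. This determines the outcome of the test and the gate $\Phi^{x_j}$. The inputs of that gate are still uniform, and its output is $\Phi_q(x)$. If the test passes, the gate is $t$-imbalanced. Hence $\Pr[W_{q,s}]\le e^{-t^2/2}$.

The evaluator is correct unless $\Phi_q(x)\ne F(x)$ for some $q\in Q$, or some event $W_{q,s}$ occurs. By~\eqref{eq:ih} and a union bound, its error is at most
\[
(k+1)\bigl(\eta+ne^{-t^2/2}\bigr)\le2(k+1)\eta=\bigl(2(k+1)\bigr)^dnL\,e^{-t^2/2}.
\]
This completes the induction.
\end{proof}

\section{Upper bounds}\label{sec:upper}

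All our constructions use the classical depth-two circuit for Parity, truncated to a window of Hamming weights as in the work of Siu, Roychowdhury and Kailath~\cite{SRK}.

For $x\in\pmo^b$, let $S$ be the number of coordinates equal to $1$. For integers $a,G\ge0$ with $a+2G+1\le b$, define $W=W_{b,a,G}$ by
\[
W(x)=1\iff S-2\sum_{i=1}^G\one[S\ge a+2i]\ge a+1.
\]

\begin{lemma}\label{lem:window}
The function $W$ has a threshold formula of depth at most $2$ and size $(G+1)b$. It agrees with one of $\pm\Par_b$ on all inputs with $a\le S\le a+2G+1$. If $\beta=\Pr[a\le\Bin(b-1,1/2)\le a+2G]$, then $\Corr(W,\Par_b)=\beta$ and $\Inf(W)=b\beta$.
\end{lemma}

\begin{proof}
The definition is a formula with $G+1$ gates, each of which reads every variable once. As a function of $S$, $W$ equals $-1$ for $S\le a$, equals $(-1)^{S-a+1}$ for $a\le S\le a+2G+1$, and equals $1$ for larger $S$. So if exactly $s$ coordinates other than $j$ equal $1$, then $D_jW=(-1)^{s-a}$ for $a\le s\le a+2G$, and $D_jW=0$ otherwise. This gives $\Inf_j(W)=\beta$, and~\eqref{eq:par} gives the correlation.
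\end{proof}

\begin{proposition}\label{prop:ub-parity}
For large $n$ and $n\le L\le n^{3/2}$, some threshold formula of depth at most $2$ and size at most $L$ has correlation $\Omega(L/n^{3/2})$ with $\Par_n$.
\end{proposition}

\begin{proof}
Take $b=n$, $G=\lfloor L/n\rfloor-1$ and $a=\lfloor(n-1)/2\rfloor-G$. Since $G\le\sqrt n$, each of the $2G+1$ values counted by $\beta$ has probability $\Omega(1/\sqrt n)$.
\end{proof}

\begin{proposition}\label{prop:ub-andreev}
For large $n=2^m$ and $n\le L\le n^{5/2}$, some threshold formula of depth at most $4$ and size at most $L$ has correlation $\Omega(\sqrt{L/n^{5/2}+1/n})$ with $A_n$.
\end{proposition}

\begin{proof}
Fix $0\le r\le m$. For $\alpha\in\pmo^r$, let $M_\alpha(z)$ be the majority of the $n/2^r$ entries $z(u)$ whose index $u$ begins with $\alpha$. Consider the function that outputs $M_\alpha(z)$, where $\alpha$ consists of the first $r$ bits of $\pi(y)$. Its correlation with $A_n$ is the expected absolute value of the average of $n/2^r$ random signs, which is $\Omega(\sqrt{2^r/n})$.

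Each block of $y$ has $b\le2n/m$ variables. Apply Lemma~\ref{lem:window} with a centered window and $G=O(\sqrt{bm})$. By Hoeffding's bound, this gives a depth-two formula $P_i$ of size $O(b^{3/2}\sqrt m)=O(n^{3/2}/m)$ that computes the parity of block $i$ except with probability $n^{-2}$. Now use the formula that outputs $1$ exactly when
\[
\bigvee_{\alpha\in\pmo^r}\Bigl([M_\alpha(z)=1]\wedge\bigwedge_{i=1}^r[P_i(y)=\alpha_i]\Bigr)
\]
holds. It has depth at most $4$, and its correlation with $A_n$ is $\Omega(\sqrt{2^r/n})-2m/n^2=\Omega(\sqrt{2^r/n})$. Its size is $n$ for $r=0$ and $O(2^rn^{3/2})$ in general. The largest $r\le m$ for which the size is at most $L$ satisfies $2^r=\Omega(L/n^{3/2}+1)$.
\end{proof}

We finish by showing that Theorem~\ref{thm:inf} cannot be extended to all depths.

\begin{proposition}\label{prop:deep}
For infinitely many $L$ there is a threshold formula of size $L$ and depth $O(\log L)$ with average sensitivity at least $L^{0.669}$.
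\end{proposition}

\begin{proof}
Take $W=W_{441,210,10}$, which has size $4851$. It satisfies $W(-x)=-W(x)$, so it is unbiased. Wallis' bound gives $\binom{440}{220}2^{-440}\ge1/\sqrt{220.5\,\pi}$. For $0\le i\le10$,
\[
\binom{440}{220\pm i}\Big/\binom{440}{220}=\prod_{l=1}^i\Bigl(1-\frac{2l-1}{220+l}\Bigr)\ge1-\frac{i^2}{220}\,.
\]
The sum of $1-i^2/220$ over $-10\le i\le10$ is $17.5$. By Lemma~\ref{lem:window},
\[
\Inf(W)\ge\frac{441\cdot17.5}{\sqrt{220.5\,\pi}}>293.
\]
Compose $W$ with itself on disjoint variables, in $h$ levels. Sizes multiply under composition, and since $W$ is unbiased, so do average sensitivities. The resulting formula has depth $2h$, size $L=4851^h$, and average sensitivity at least $293^h\ge L^{0.669}$.
\end{proof}

So the bound $L^{2/3+o(1)}$ holds at depth $o(\log L/\log\log L)$ and fails at depth $O(\log L)$. We leave open whether threshold formulas of unrestricted depth have average sensitivity $O(L^{1-\varepsilon})$ for some $\varepsilon>0$.

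\end{document}
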